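\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theor]{Remark}
\newtheorem{question}[theor]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\PU}{PU}
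\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Closed geodesics and superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a superrigidity theorem for all real and complex hyperbolic lattices whose hypothesis involves only closed geodesics. If an analytic map, equivariant for a Zariski dense representation into a noncompact simple group, sends a generic set of closed geodesics into proper totally geodesic subspaces, then the representation extends and the map is a homothety. In the holomorphic setting one generic geodesic is enough. This answers a question of Baldi, Miller, Stover and Ullmo on period maps, strengthens their results on Siu's immersion problem, and gives a criterion for superrigidity in terms of one eigenvalue of one element.
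\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and Motivation}

Lattices in $\SO(1,n)$ and $\SU(1,n)$ lie outside the scope of the superrigidity theorem of Margulis \cite{Margulis}, and some of them have unbounded Zariski dense representations that do not come from the ambient group. Fisher \cite[Qtn.\ 3.15]{Fisher} asked for conditions on a representation of such a lattice which guarantee that it \emph{extends}, that is, agrees with a continuous homomorphism defined on the ambient group.

One source of such conditions is the work of Bader, Fisher, Miller and Stover \cite{BFMS1,BFMS2} and of Baldi and Ullmo \cite{BU} on totally geodesic submanifolds. It led Baldi, Miller, Stover and Ullmo \cite{BMSU} to call a representation \emph{rich} when it loses Zariski density on infinitely many maximal totally geodesic submanifolds of dimension at least two. They proved that rich representations extend under additional hypotheses, and Maldague \cite{Maldague} recently removed those hypotheses for real hyperbolic lattices. By the same body of work, only certain arithmetic lattices have that many submanifolds, so richness says nothing about any other lattice.

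Every lattice has infinitely many closed geodesics. They carry no unipotent dynamics, however, and the literal translation of richness to dimension one does not imply extension \cite[Rmk.\ 1.15]{BMSU}. We show that closed geodesics do detect superrigidity when the representation is viewed through an equivariant real analytic map. A harmonic map, a holomorphic map and a period map are all examples.

\medskip

Throughout, $X$ is real or complex hyperbolic $n$-space with $n\ge2$, with curvature $-1$ or in $[-4,-1]$ respectively. In the complex case we also write $X=\B^n$. The identity component of the isometry group is $G=\G(\R)^0$, where $\G$ is connected, adjoint and $\R$-simple. We fix a torsion-free lattice $\Gamma\subset G$ and set $S=\Gamma\backslash X$. Neither arithmeticity nor cocompactness is assumed.

A \emph{geodesic subspace} of $S$ is a closed subset that is the image of a complete totally geodesic subspace $Y\subset X$ of positive dimension on which the stabilizer of $Y$ in $\Gamma$ acts with finite covolume. Closed geodesics are examples.

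\begin{defi}\label{def:generic}
A set of geodesics of $S$ is \emph{generic} if it is not contained in a finite union of proper geodesic subspaces. When $X=\B^n$, it is \emph{complex generic} if it is not contained in a finite union of proper complex geodesic subspaces.
\end{defi}

The second notion is the one used in \cite{BMSU}. Note that it allows a set consisting of a single closed geodesic.

\subsection{Siu's immersion problem}

We begin with the application that is easiest to state. Siu asked whether holomorphic embeddings between compact ball quotients of dimension at least two are totally geodesic; see \cite[Qtn.\ 1.2]{BMSU}. Cao and Mok \cite{CaoMok} proved this when the target has less than twice the dimension of the source. In arbitrary codimension, \cite[Thm.\ 1.6]{BMSU} gives the same conclusion for an immersion between finite-volume ball quotients that takes a complex generic sequence of closed geodesics into proper totally geodesic subvarieties. We do not decide Siu's problem, but we obtain the following criteria.

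\begin{theor}\label{thm:siu}
Let $\rho:\Gamma\to\PU(1,m)$ be a homomorphism, and let $f:\B^n\to\B^m$ be a nonconstant $\rho$-equivariant holomorphic map whose image lies in no proper complex subball. Suppose that one of the following holds.
\begin{enumerate}
\item Each member of some complex generic set of geodesics of $S$ has a lift that $f$ maps into a proper complex subball.
\item For one loxodromic $\gamma\in\Gamma$ whose closed geodesic is complex generic, the translation length of $\rho(\gamma)$ is at least that of $\gamma$.
\end{enumerate}
Then $m=n$ and $f$ is an isometry.
\end{theor}

Here $f$ need not be an immersion and $\rho(\Gamma)$ need not be discrete. In (1) the subballs are arbitrary. In particular they need not project to subvarieties, which is what the use of the geometric Zilber--Pink theorem in \cite{BMSU} requires.

\subsection{Degenerate geodesics and the main theorem}

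Let $\HH$ be a connected adjoint $\R$-simple group with $\HH(\R)$ noncompact, and let $X_H$ be its symmetric space.

\begin{defi}
Let $u:X\to X_H$ be equivariant for a representation of $\Gamma$. A geodesic of $S$ is \emph{degenerate} for $u$ if one, and hence each, of its lifts is mapped by $u$ into a proper totally geodesic subspace of $X_H$.
\end{defi}

The subspace may vary with the geodesic, and its dimension and type are unrestricted. Our main result is the following.

\begin{theor}\label{thm:main}
Let $\rho:\Gamma\to\HH(\R)$ have Zariski dense image, and let $u:X\to X_H$ be a $\rho$-equivariant real analytic map. If the set of degenerate closed geodesics is generic, then $\rho$ extends to an isomorphism $\G\to\HH$, and $u$ is the induced homothety.
\end{theor}

When $\Gamma$ is cocompact, $\rho$ has a unique equivariant harmonic map \cite{Corlette}, which is analytic by elliptic regularity. If $\rho$ extends, this map is the homothety and all geodesics are degenerate. Since closed geodesics are dense in $S$, we get a necessary and sufficient condition of the kind Fisher asked for.

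\begin{cor}
Let $\Gamma$ be cocompact. A Zariski dense representation $\Gamma\to\HH(\R)$ extends if and only if the closed geodesics that are degenerate for its harmonic map form a generic set. If $S$ has no proper geodesic subspace of dimension at least two, it extends if and only if infinitely many closed geodesics are degenerate.
\end{cor}

The last sentence covers, among others, all closed hyperbolic surfaces.

\begin{rmk}
Analytic cannot be replaced by smooth in Theorem~\ref{thm:main}. Perform a small Fenchel--Nielsen twist on a closed hyperbolic surface. The new holonomy is Zariski dense and does not extend. Yet the two surfaces are related by a diffeomorphism that is an isometry outside a thin collar, and infinitely many closed geodesics avoid the collar.
\end{rmk}

\subsection{Holomorphic and VHS results}

In this subsection $X=\B^n$. By a period map we mean that of a polarized integral variation of Hodge structure (VHS), with the Hodge metric on the target. Holomorphic maps to arithmetic Hermitian locally symmetric manifolds are included. The following is \cite[Qtn.\ 1.7]{BMSU}.

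\begin{question}[Baldi--Miller--Stover--Ullmo]\label{qtn}
Must a period map on $S$ have totally geodesic image if it takes a complex generic sequence of closed geodesics to closed geodesics?
\end{question}

The answer is yes, and one geodesic arc can suffice.

\begin{theor}\label{thm:period}
Let $\Phi:S\to\Gamma_D\backslash D$ be a nonconstant period map, with lift $f:\B^n\to D$. Suppose that each member of some complex generic set of geodesics has a lift containing an arc that $f$ maps into a geodesic of $D$. Then either
\begin{enumerate}
\item $f$ is a totally geodesic embedding, or
\item $f(\B^n)$ is an open subset of a totally geodesic holomorphic disc in $D$.
\end{enumerate}
In both cases the closure of $\Phi(S)$ is a totally geodesic subvariety.
\end{theor}

The second case occurs; see Remark~\ref{rmk:hirzebruch}.

Our last theorem concerns weight one. Let $D_{p,q}$ be the bounded symmetric domain of $\PU(p,q)$. For $h\in\PU(p,q)$, let $r(h)$ be the spectral radius of any lift of $h$ to $\mathrm{U}(p,q)$. Write $\ell(\gamma)$ for the translation length of $\gamma\in\Gamma$, so that $r(\gamma)=e^{\ell(\gamma)}$.

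\begin{theor}\label{thm:eigen}
Let $\rho:\Gamma\to\PU(p,q)$ admit an equivariant holomorphic map $\B^n\to D_{p,q}$, and let $\HH$ be the real Zariski closure of its image. Then $r(\rho(\gamma))\le r(\gamma)$ for every loxodromic $\gamma\in\Gamma$. If equality holds for one $\gamma$ whose closed geodesic is complex generic, then there is a homomorphism of algebraic groups $\HH\to\G$ whose composition with $\rho$ is the inclusion of $\Gamma$. In particular $\rho$ extends if $\HH$ is connected, adjoint and simple.
\end{theor}

The inequality is the Schwarz lemma, and the content lies in the case of equality. One may compare it with the rigidity of representations with maximal Toledo invariant \cite{KM}, where the maximality is that of an integral over all of $S$.

\subsection{Outline of the paper}

The proof of Theorem~\ref{thm:main} has two steps. In Section~\ref{sec:dyn} we show that an analytic condition satisfied by a generic set of closed geodesics is satisfied by all geodesics. Statements of this kind go back to Zeghib \cite{Zeghib}, and analyticity is used in a similar way by Filip, Fisher and Lowe \cite{FFL}. We give a proof that covers finite volume.

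The second step, in Section~\ref{sec:hull}, shows that a flow-invariant analytic family of subspaces of a flat bundle is algebraic, and is equivariant under the Zariski closure of the graph of $\rho$. It plays the part that the algebraic hull plays for Eskin, Filip and Wright \cite{EFW}. That contraction forces invariant objects to be polynomial is an old principle, going back to Poincar\'e and used for instance in \cite{BFL,Filip}. The passage from separately rational maps to superrigidity is due to Margulis \cite{Margulis}. He obtains separate rationality from centralizers in higher rank, and we obtain it from closed geodesics.

Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:main}. Section~\ref{sec:hodge} collects standard facts on period maps and harmonic maps, and Section~\ref{sec:proofs} proves the three holomorphic theorems.

\section{Dynamics background and invariant sets}\label{sec:dyn}

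Let $\cG$ be the space of oriented geodesics of $X$. It is a homogeneous space of $G$, and we identify $c\in\cG$ with its pair of endpoints $(c^+,c^-)$. When $X=\B^n$, let $\cL$ be the space of complex lines, meaning complex totally geodesic discs. Each geodesic lies in exactly one complex line.

\subsection{Results from homogeneous dynamics}

For a totally geodesic $Y\subset X$ of real dimension at least two, let $W_Y\subset G$ be the group generated by the transvections along its geodesics. It is generated by unipotent elements. It is transitive on the oriented geodesics of $Y$, and on the complex lines of $Y$ if $Y$ is complex. A closed connected subgroup of $G$ with no fixed point in $X\cup\partial X$ preserves a unique minimal totally geodesic subspace $Y$, which has dimension at least two, and it contains $W_Y$ \cite[Sec.\ 4]{CG}. If it is the identity component of a closed subgroup $F$ in which $\Gamma\cap F$ is a lattice, then $Y$ projects to a geodesic subspace of $S$.

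We use the following known results.

\begin{theor}\label{thm:homog}\hfill
\begin{enumerate}
\item \textup{(Ratner \cite{Ratner}, Shah \cite{Shah}.)} Let $T\subset G$ be either a group $W_Y$, or the image of a polynomial map from $\R$ to a unipotent subgroup that takes $0$ to the identity. Then the closure of $\Gamma T$ is $\Gamma F$, for a closed subgroup $F\supset T$ in which $\Gamma\cap F$ is a lattice.
\item \textup{(Mozes--Shah \cite{MS}.)} Let $N_i$ be a sequence of distinct geodesic subspaces of $S$ of dimension at least two. After passing to a subsequence, they are all contained in a geodesic subspace $N$, possibly $S$, whose geodesics are limits of geodesics of the $N_i$. If the $N_i$ are complex, then so is $N$, and its complex lines are limits of complex lines of the $N_i$.
\end{enumerate}
\end{theor}

Part (2) is the geometric form of the Mozes--Shah theorem, applied to the homogeneous measures attached to the $N_i$. No mass escapes, by the nondivergence theorem of Dani and Margulis, since all the $N_i$ meet a fixed compact set. See \cite[Sec.\ 3]{BFMS1} and \cite[Sec.\ 8]{BFMS2} for the translation between measures and subspaces.

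\begin{prop}\label{prop:lines}
Let $X=\B^n$, and let $\cZ\subsetneq\cL$ be closed and $\Gamma$-invariant. Then the members of $\cZ$ project into a finite union of proper complex geodesic subspaces of $S$.
\end{prop}

\begin{proof}
Call a complex geodesic subspace full if all its complex lines belong to $\cZ$. A full subspace is proper. By Theorem~\ref{thm:homog}(1) applied to $W_L$, each $L\in\cZ$ projects into a full subspace, and hence into a maximal one. If there were infinitely many maximal full subspaces, Theorem~\ref{thm:homog}(2) would put infinitely many of them inside a single subspace, which would be full because $\cZ$ is closed.
\end{proof}

Thus a complex generic set of geodesics always has a member whose complex line avoids any finitely many given proper closed invariant subsets of $\cL$.

\subsection{Coordinates at a closed geodesic}\label{sec:coord}

Let $\gamma\in\Gamma$ be loxodromic, with axis $c$ and attracting fixed point $c^+$. Let $\fu$ be the Lie algebra of the unipotent radical of the stabilizer of $c^-$. The map $x\mapsto\exp(x)c^+$ identifies $\fu$ with $\partial X\smallsetminus\{c^-\}$. We call this the \emph{linear chart} of $\gamma$.

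Write $\fu=\fu_1\oplus\fu_2$ for the root space decomposition, where $\fu_2=0$ in the real case, and put $\delta_t(x_1+x_2)=tx_1+t^2x_2$ for $t\in\R$. In the linear chart, $\gamma$ acts as the linear contraction
\[
B=\delta_{\tau}\circ m,\qquad \tau=e^{-\ell(\gamma)},
\]
where $m$ is orthogonal and commutes with every $\delta_t$. A function $\psi$ analytic near $0\in\fu$ has an expansion $\psi=\sum_k\psi_k$ in polynomials satisfying $\psi_k\circ\delta_t=t^k\psi_k$.

\begin{lem}\label{lem:dilate}
Let $\Sigma\subset\fu$ satisfy $B\Sigma=\Sigma$. If $\psi$ vanishes on $\Sigma$ near $0$, then every $\psi_k$ vanishes on all of $\Sigma$. If $\Sigma$ is an analytic set near $0$, then $\delta_t\Sigma\subset\Sigma$ for all $t\in\R$.
\end{lem}

\begin{proof}
Suppose that $\psi_0,\dots,\psi_{k-1}$ vanish on $\Sigma$, and let $x\in\Sigma$. For large $j$,
\[
0=\tau^{-kj}\psi(B^jx)=\psi_k(m^jx)+O(\tau^j).
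\]
Letting $j\to\infty$ along a sequence with $m^j\to1$ gives $\psi_k(x)=0$. For the second claim, apply this to the equations of $\Sigma$. It shows that $B^j\delta_tx=\delta_tB^jx$ lies in $\Sigma$ for large $j$, so $\delta_tx\in\Sigma$.
\end{proof}

\subsection{Analytic invariant sets}

Closed invariant subsets of $\cG$ can be very wild. The analytic ones satisfy an analogue of Proposition~\ref{prop:lines}. Recall that any intersection of real analytic subsets of a manifold is analytic \cite[Ch.\ V]{Narasimhan}, and that the isolated points of an analytic subset do not accumulate.

\begin{prop}\label{prop:analytic}
Let $\cZ\subsetneq\cG$ be a closed $\Gamma$-invariant real analytic subset. Then the set of closed geodesics of $S$ with a lift in $\cZ$ is not generic.
\end{prop}

\begin{proof}
Call a geodesic subspace of dimension at least two full if all its oriented geodesics belong to $\cZ$. As in Proposition~\ref{prop:lines}, full subspaces are proper and only finitely many are maximal. All closed geodesics meet a fixed compact subset of $S$, so only finitely many lift to isolated points of $\cZ$. It remains to show that if the axis $c$ of $\gamma\in\Gamma$ is a nonisolated point of $\cZ$, then it projects into a full subspace.

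Use the linear charts of $\gamma$ and $\gamma^{-1}$ as coordinates $(x,y)$ for the two endpoints. Then $c=(0,0)$, and $\gamma$ contracts $x$ and expands $y$. Take points $(x_k,y_k)\ne(0,0)$ of $\cZ$ tending to $c$. Passing to a subsequence, and reversing all orientations if necessary, we may assume $x_k\ne0$. A suitable positive power of $\gamma^{-1}$ moves $x_k$ into a fixed compact subset of $\fu\smallsetminus\{0\}$ and makes $y_k$ smaller. In the limit we find a point $(x,0)\in\cZ$ with $x\ne0$.

Apply Lemma~\ref{lem:dilate} to $\Sigma=\{x':(x',0)\in\cZ\}$. It shows that $\cZ$ contains $\theta(t)c$ for all $t$, where $\theta(t)=\exp(\delta_tx)$. Let $F$ be the group given by Theorem~\ref{thm:homog}(1) for the polynomial curve $\theta$. Since $\cZ$ is closed and $\Gamma$-invariant, $Fc\subset\cZ$.

The only fixed point of $\theta(1)$ in $X\cup\partial X$ is $c^-$. Suppose that $F^0$ fixes $c^-$. Then so does $F$. Since $F$ is noncompact, $\Gamma\cap F$ is a nontrivial subgroup of the cyclic group $\Gamma_{c^-}$, so it contains a positive power of $\gamma$. The eigenvalues of this element on the Lie algebra of $F$ have modulus at most one. Some have modulus less than one, because $F\cap\exp\fu$ has positive dimension. So $F$ is not unimodular, which is impossible for a group with a lattice.

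Hence $F^0$ has no fixed point. Its minimal invariant subspace $Y$ projects to a geodesic subspace $N$, and $c^-\in\partial Y$ because $\theta(1)$ preserves $Y$. The subspaces $\gamma^jY$ with $j\ge0$ then all meet a fixed ball. The $\Gamma$-translates of $Y$ form a locally finite family, so a power of $\gamma$ preserves $Y$, and $c\subset Y$. Finally $W_Yc\subset Fc\subset\cZ$, so $N$ is full.
\end{proof}

\section{General statement: from analytic to algebraic families}\label{sec:hull}

\subsection{Analytic families of subspaces}

In this section $\HH$ is any real linear algebraic group, $\rho:\Gamma\to\HH(\R)$ has Zariski dense image, and $V$ is a finite-dimensional real representation of $\HH$. Let $\LL\subset\G\times\HH$ be the Zariski closure of the graph of $\rho$, and set
\[
\NN=\{h\in\HH:(1,h)\in\LL\}.
\]
By the Borel density theorem $\LL$ surjects onto both factors. So $\NN$ is normal in $\HH$, and $\HH/\NN$ is a quotient of $\G$. Since $\G$ is adjoint and $\R$-simple, we have the following alternative.

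\begin{lem}\label{lem:goursat}
Either $\NN=\HH$ and $\LL=\G\times\HH$, or there is an isomorphism $\HH/\NN\to\G$ taking the class of $\rho(\gamma)$ to $\gamma$ for all $\gamma\in\Gamma$.
\end{lem}

Fix a base point $c_0\in\cG$.

\begin{defi}
An \emph{analytic family} assigns to each $c\in\cG$ a subspace $E(c)\subset V$ such that $E(\gamma c)=\rho(\gamma)E(c)$ for $\gamma\in\Gamma$, and
\[
E(gc_0)=\Span\{s_i(g)\}\qquad(g\in G)
\]
for some collection, possibly infinite, of real analytic maps $s_i:G\to V$. Its \emph{regular set} $\Omega\subset\cG$ is the set where $\dim E(c)$ is maximal.
\end{defi}

The complement of $\Omega$ is cut out by minors, so it is a proper closed invariant analytic subset of $\cG$. In particular $\Omega$ is open and dense. If $E(c)$ depends only on the complex line $L$ containing $c$, we write $E(L)$ and regard $\Omega$ as a subset of $\cL$.

\subsection{The main statement}

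\begin{theor}\label{thm:hull}
Let $E$ be an analytic family, and let $(a,h)\in\LL(\R)$ with $a\in G$. If $c$ and $ac$ belong to $\Omega$, then $E(ac)=hE(c)$. In particular $E(c)$ is invariant under $\NN(\R)$ for every $c\in\Omega$.
\end{theor}

The proof uses three lemmas. In the first, $r$ denotes the spectral radius.

\begin{lem}\label{lem:poincare}
Let $B$ be a linear automorphism of a Euclidean space $\fu$ with $\|B\|\le e^{-\ell}<1$, and let $A\in\mathrm{GL}(V)$. Let $\phi$ be a germ at $0$ of an analytic map $\fu\to\PP(V)$ with $\phi(Bx)=A\phi(x)$. Then $\phi$ lifts to a polynomial map $\fu\to V$ of degree at most $\ell^{-1}\log\bigl(r(A)r(A^{-1})\bigr)$.
\end{lem}

\begin{proof}
Choose an analytic lift $v$ of $\phi$. Then $Av(0)=\lambda v(0)$ for some $\lambda\in\R^\times$. With $T=\lambda^{-1}A$ we have $v(Bx)=\kappa(x)Tv(x)$, where $\kappa$ is analytic and $\kappa(0)=1$. The product $\prod_{j\ge0}\kappa(B^jx)$ converges uniformly on a complex neighbourhood of $0$. Multiplying $v$ by it, we arrange that $v(Bx)=Tv(x)$.

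The homogeneous part $v_k$ of degree $k$ of the Taylor series of $v$ then satisfies $v_k(x)=T^{-j}v_k(B^jx)$ for all $j\ge0$. The right side is $O(\|T^{-j}\|e^{-jk\ell})$. Hence $v_k=0$ once $e^{k\ell}>r(T^{-1})$, and $r(T^{-1})\le r(A)r(A^{-1})$.
\end{proof}

If $S$ has cusps, this degree bound need not be uniform over $\Gamma$. We therefore fix a Zariski dense Schottky subgroup $\Delta\subset\Gamma$ \cite{Benoist}, with limit set $\Lambda\subset\partial X$. Its orbit map is a quasi-isometric embedding, and the axes of its elements are dense in $\Lambda\times\Lambda$.

\begin{lem}\label{lem:unique}
Let $I\subset\partial X$ be a connected open set meeting $\Lambda$. An analytic function on $I$ that vanishes on $I\cap\Lambda$ is zero.
\end{lem}

\begin{proof}
Some $\gamma\in\Delta$ has its attracting fixed point in $I$. Work in its linear chart. By Lemma~\ref{lem:dilate}, each polynomial $\psi_k$ in the expansion of the function vanishes on $\Lambda\cap\fu$. The Zariski closure of $\Lambda$ in the flag variety of $\G$ is $\Delta$-invariant, so it is the whole variety. Thus every $\psi_k$ is zero.
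\end{proof}

Call a subset of a connected open set a \emph{set of uniqueness} if no nonzero analytic function on the open set vanishes on it. The next lemma is a version of the classical fact that separately rational functions are rational.

\begin{lem}\label{lem:separate}
Let $I,J$ be connected open subsets of real vector spaces, with sets of uniqueness $I_0\subset I$ and $J_0\subset J$. Let $\psi$ be analytic on $I\times J$. Suppose that $\psi(x,\cdot)$ is rational for each $x\in I_0$, and that $\psi(\cdot,y)$ is a quotient of polynomials of degree at most $d$ for each $y\in J_0$. Then $\psi$ is rational.
\end{lem}

\begin{proof}
Let $w(x,y)$ be the row vector with entries $x^\alpha$ and $x^\alpha\psi(x,y)$ for $|\alpha|\le d$, and let $M$ be its length. For any $x_1,\dots,x_M\in I$, the determinant with rows $w(x_j,y)$ vanishes for $y\in J_0$, and hence for all $y\in J$. So the rows $w(x,\cdot)$ with $x\in I_0$, whose entries lie in the field $\R(y)$, span a proper subspace of $\R(y)^M$. They are therefore annihilated by a nonzero column of polynomials in $y$. This gives polynomials $P,Q$ in $(x,y)$, not both zero, with $P+Q\psi=0$ on $I_0\times J$, and hence on $I\times J$. Necessarily $Q\ne0$.
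\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
Assume that $E$ is not identically zero. Replacing $V$ and $E$ by an exterior power, we may suppose that $\dim E=1$ on $\Omega$. Then $E$ is an equivariant analytic map $\phi:\Omega\to\PP(V)$.

By Lemma~\ref{lem:unique}, applied in each variable, $\Omega$ meets $\Lambda\times\Lambda$. Choose connected open sets $I,J\subset\partial X$ meeting $\Lambda$ with $I\times J\subset\Omega$. Take them so small that each lies in a fixed linear chart and $\phi(I\times J)$ lies in an affine chart of $\PP(V)$. Let $I_0$ and $J_0$ be the sets of first and second endpoints of the axes of elements of $\Delta$ that lie in $I\times J$. They are dense in $I\cap\Lambda$ and $J\cap\Lambda$, so they are sets of uniqueness.

For $\gamma\in\Delta$, both $\log\|\rho(\gamma)\|$ and $\log\|\rho(\gamma)^{-1}\|$ are at most a constant times the word length of $\gamma$, which is comparable to its displacement in $X$. Applying this to powers of $\gamma$, we find a constant $C$ with
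\[
\log\bigl(r(\rho(\gamma))\,r(\rho(\gamma)^{-1})\bigr)\le C\,\ell(\gamma)\qquad(\gamma\in\Delta),
\]
the spectral radii being computed on $V$.

Let $(x_0,y_0)\in I\times J$ be the axis of $\gamma\in\Delta$. Near $x_0$ we have $\phi(\gamma x,y_0)=\rho(\gamma)\phi(x,y_0)$. By Lemma~\ref{lem:poincare}, the germ of $\phi(\cdot,y_0)$ at $x_0$ is given by polynomials of degree at most $C$ in the linear chart of $\gamma$. Two linear charts differ by the action of an element of $G$, which is a birational map whose degree is bounded independently of the element. So, by analytic continuation, $\phi(\cdot,y_0)$ is rational on $I$, of degree bounded independently of $y_0\in J_0$. Using $\gamma^{-1}$, we see in the same way that $\phi(x_0,\cdot)$ is rational for $x_0\in I_0$. By Lemma~\ref{lem:separate}, $\phi$ is rational on $I\times J$.

The endpoints of $gc_0$ are rational functions of $g$. Clearing denominators, we obtain a nonzero regular map $\Psi:\G\to V$ such that $\Psi(g)\in E(gc_0)$ for $g$ in a nonempty open subset of $G$. The analytic maps $\Psi\wedge s_i$ vanish there, so they vanish on the connected group $G$. Hence $\Psi(g)\in E(gc_0)$ whenever $gc_0\in\Omega$. The equivariance of $E$ now gives
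\begin{equation}\label{eq:wedge}
\Psi(ag)\wedge h\Psi(g)=0\qquad\text{for all }g\in G
\end{equation}
when $(a,h)=(\gamma,\rho(\gamma))$ with $\gamma\in\Gamma$. Condition \eqref{eq:wedge} is Zariski closed in $(a,h)$, so it holds on $\LL$. This proves $E(ac)=hE(c)$ for a dense set of $c\in\Omega\cap a^{-1}\Omega$, and continuity gives the rest.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:main}

We return to the hypotheses of Theorem~\ref{thm:main}. Let $\fh$ be the Lie algebra of $\HH(\R)$. For $y\in X_H$, let $\sigma_y\in\End(\fh)$ be the Cartan involution at $y$. The map $y\mapsto\sigma_y$ is analytic, and is equivariant for the action of $\HH$ on $\End(\fh)$ by conjugation.

Let $Y\subsetneq X_H$ be totally geodesic of positive dimension, and let $\fh_Y$ be the Lie algebra generated by the infinitesimal transvections along $Y$. Then $0\ne\fh_Y\ne\fh$, and $\sigma_y$ preserves $\fh_Y$ for every $y\in Y$. A point lies on a geodesic, so in the definition of degeneracy we may always take the subspace to have positive dimension.

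\begin{lem}\label{lem:span}
No nonempty set of involutions $\sigma_y$ with $y\in Y$ spans an $\HH(\R)$-invariant subspace of $\End(\fh)$.
\end{lem}

\begin{proof}
Such a span would contain $\sigma_z$ for every $z\in X_H$, so all Cartan involutions would preserve $\fh_Y$. Their products in pairs generate $\Ad\HH(\R)^0$. Thus $\fh_Y$ would be an ideal of the simple Lie algebra $\fh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subspaces
\[
E(c)=\Span\{\sigma_{u(x)}:x\in c\}\subset\End(\fh)
\]
form an analytic family, spanned by the maps $g\mapsto\sigma_{u(gx)}$ with $x\in c_0$. By Proposition~\ref{prop:analytic} applied to $\cG\smallsetminus\Omega$, some degenerate closed geodesic has a lift $c\in\Omega$. Choose $Y$ as above with $u(c)\subset Y$.

By Theorem~\ref{thm:hull}, $E(c)$ is invariant under $\NN(\R)$. Lemma~\ref{lem:span} shows that $\NN\ne\HH$. As $\HH$ is adjoint and $\R$-simple, $\NN$ is trivial. By Lemma~\ref{lem:goursat}, $\rho$ extends to an isomorphism $\G\to\HH$.

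Use this isomorphism to identify $\HH$ with $\G$ and $X_H$ with $X$, so that $\LL$ is the diagonal. We must show that $u$ is the identity. Note first that if $\sigma_z$ preserves $\fh_Y$, then $z\in Y$. Indeed, the geodesic symmetry at $z$ then preserves the limit set $\partial Y$ of the corresponding group, and hence preserves $Y$. So $z$ is the midpoint of two points of $Y$.

Fix $x\in c$. For $a\in G$ with $ac\in\Omega$, Theorem~\ref{thm:hull} gives $a^{-1}E(ac)=E(c)$. Every element of $E(c)$ preserves $\fh_Y$, so
\[
a^{-1}u(ax)\in Y.
\]
By continuity this holds for all $a\in G$. Replace $a$ by $ak$, with $k$ in the stabilizer of $x$. We find that $Y$ contains the whole sphere centred at $x$ through $a^{-1}u(ax)$. Since $Y\ne X$, this sphere has radius zero. Thus $u(ax)=ax$ for all $a\in G$.
\end{proof}

\section{Preliminaries on period maps and harmonic maps}\label{sec:hodge}

From now on $X=\B^n$. A period map lifts to an equivariant, holomorphic and horizontal map $f:\B^n\to D$. Here $D$ is homogeneous under a semisimple group $H$, with compact stabilizers, and the projection $D\to X_H$ is a Riemannian submersion for the Hodge metric. Let $u:\B^n\to X_H$ be the composite. We use the following standard facts.

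\begin{itemize}
\item[(H1)] Horizontal vectors are orthogonal to the fibres of $D\to X_H$. The geodesics of $D$ orthogonal to the fibres are the orthogonal lifts of geodesics of $X_H$, and they are orbits of one-parameter subgroups of $H$.
\item[(H2)] The map $u$ is harmonic \cite{CT} and Lipschitz \cite{GS}.
\item[(H3)] After passing to a finite-index subgroup of $\Gamma$, the algebraic monodromy group is connected and semisimple, and $f$ takes values in a Mumford--Tate subdomain homogeneous under it \cite{Andre}, \cite[Ch.\ III]{GGK}. This subdomain is a product indexed by the simple factors of the group, and $f$ is constant in the compact factors.
\item[(H4)] The closure of the image of a period map is an irreducible analytic subvariety, in which the image contains a dense open set \cite{Griffiths}.
\end{itemize}

We also need two well-known consequences of convexity.

\begin{lem}\label{lem:convex}\hfill
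\begin{enumerate}
\item A $\Gamma$-equivariant Lipschitz harmonic map $u:\B^n\to\B^n$ is the identity.
\item Let $f:\B^n\to\B^m$ be nonconstant, holomorphic and $\rho$-equivariant, with image in no proper complex subball. Then $\rho(\Gamma)$ is Zariski dense in $\PU(1,m)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $S$ is complete and of finite volume, integration against cutoff functions shows that a smooth subharmonic function on $\B^n$ with bounded $\Gamma$-invariant differential is harmonic.

For (1), the function $\sqrt{1+d^2}$ on $\B^n\times\B^n$ is convex, and off the diagonal its Hessian has a one-dimensional kernel. Its pullback by the harmonic immersion $x\mapsto(x,u(x))$ is therefore subharmonic, and strictly so wherever $u(x)\ne x$. Hence there is no such $x$.

For (2), suppose not. By \cite[Sec.\ 4]{CG}, a finite-index subgroup of $\Gamma$ fixes a point of $\partial\B^m$ or preserves a proper totally geodesic subspace $Y\subset\B^m$, possibly a point. Let $\beta$ be a Busemann function in the first case, and $\log\cosh d(\cdot,Y)$ in the second. Then $\beta$ is plurisubharmonic with bounded invariant differential. It is strictly plurisubharmonic everywhere in the first case, and off $Y$ in the second. By the Schwarz lemma $f$ is Lipschitz, so $\beta\circ f$ is harmonic. As $f$ is nonconstant, we must be in the second case with $f(\B^n)\subset Y$. By hypothesis $Y$ is not complex, so it is totally real. This forces $f$ to be constant, a contradiction.
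\end{proof}

\section{Proofs of Theorems \ref{thm:period}, \ref{thm:eigen} and \ref{thm:siu}}\label{sec:proofs}

A holomorphic identity that holds on a geodesic arc holds on the whole complex line containing it. This is why Proposition~\ref{prop:lines} can now take the place of Proposition~\ref{prop:analytic}.

\begin{proof}[Proof of Theorem~\ref{thm:period}]
The hypothesis is preserved on passing to a finite cover of $S$. By (H1) and (H3) we may assume that $D=D_1\times\dots\times D_k$, and that the monodromy $\rho$ is Zariski dense in $\HH=\HH_1\times\dots\times\HH_k$, with each $\HH_i$ adjoint, simple and noncompact. Each component $f_i:\B^n\to D_i$ is then nonconstant.

Regard $\eta\in\fh$ as a holomorphic vector field on $D$. For $L\in\cL$, put
\[
\fs(L)=\{\eta\in\fh:\ \eta(f(z))\wedge df_z(\xi)=0\ \text{ for all }z\in L,\ \xi\in T_zL\},
\]
with the wedge taken over $\C$. The annihilators of the spaces $\fs(L)$ form an analytic family in $\fh^*$. Indeed, they are spanned by the functionals
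\[
\eta\longmapsto\operatorname{Re}\bigl\langle\eta(f(z))\wedge df_z(\xi),\ \eta'(f(z))\wedge\eta''(f(z))\bigr\rangle,\qquad\eta',\eta''\in\fh,
\]
which depend analytically on $(z,\xi)$.

The complement of the regular set is a proper closed invariant subset of $\cL$. So is the set of lines on which a given $f_i$ is constant. By Proposition~\ref{prop:lines}, one of the arcs in the hypothesis lies in a regular line $L$ on which no $f_i$ is constant.

No $f_i$ is constant on that arc. Hence the geodesic of $D$ containing its image is tangent to a horizontal vector. By (H1) it is an integral curve of some $\eta\in\fh$, and $\eta$ has nonzero component in every $\fh_i$. The holomorphic identity $\eta\wedge df=0$ holds along the arc, and hence on $L$. Thus $\eta\in\fs(L)$. By Theorem~\ref{thm:hull}, $\fs(L)$ is invariant under $\NN(\R)$.

Suppose that $\NN$ is nontrivial. Then it contains a simple factor, say $\HH_1$. The space $\fs(L)\cap\fh_1$ is an ideal of $\fh_1$ containing $[\fh_1,\eta]\ne0$, so $\fh_1\subset\fs(L)$. At each point where $f|_L$ is an immersion, the complex line tangent to $f|_L$ therefore contains the whole tangent space of $D_1$. It follows that $D_1$ is a disc, and that the other $f_i$ are constant on $L$. By the choice of $L$ we get $k=1$, which is case (2).

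Suppose that $\NN$ is trivial. By Lemma~\ref{lem:goursat} we may identify $\HH$ with $\G$ and $\rho$ with the inclusion. By (H2) and Lemma~\ref{lem:convex}(1), $u$ is the identity. So $f$ takes each geodesic of $\B^n$ to an orthogonal lift of itself, which is a geodesic by (H1). This is case (1).

In either case, $f(\B^n)$ is open in a totally geodesic subdomain. By (H4) this subdomain is an irreducible component of the preimage of the closure of $\Phi(S)$, so it maps onto that closure.
\end{proof}

\begin{rmk}\label{rmk:hirzebruch}
Let $S$ be Hirzebruch's ball quotient \cite{Hirzebruch}, the minimal resolution of the Kummer cover of exponent five of the plane branched along the complete quadrilateral. Three concurrent lines of the arrangement give a map from $S$ onto the Fermat quintic, which is an arithmetic curve. This map is defined over $\R$. A component of $S(\R)$ is a compact totally real geodesic surface. Its closed geodesics form a complex generic set, and they are all mapped into the real locus of the quintic, which is geodesic. So case (2) of Theorem~\ref{thm:period} occurs. The example also shows that generic cannot be replaced by complex generic in Theorem~\ref{thm:main}.
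\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
Let $f:\B^n\to D_{p,q}$ be the equivariant map, with $D_{p,q}$ realized as the set of $p\times q$ matrices of operator norm less than one. The point $f(x)$ determines a Hodge decomposition of $\C^{p+q}$ and a Hodge norm $\|\cdot\|_x$. For a unit tangent vector $\xi$ at $x$, let $\Theta(\xi)\in\mathfrak{su}(p,q)$ be the infinitesimal transvection at $f(x)$ with velocity $df(\xi)$.

Choose coordinates in which the complex line $L$ tangent to $\xi$ is the unit disc, $\xi$ is the vector $1$ at the origin, and $f(0)=0$. Then
\[
\Theta(\xi)=\begin{pmatrix}0&Z\\ Z^*&0\end{pmatrix},\qquad Z=df(\xi).
\]
By the Schwarz lemma $\|f(z)/z\|\le1$ on $L$, so $\|\Theta(\xi)\|_x\le1$.

Along a unit speed geodesic, the derivative of $\log\|v\|_x$ for a fixed $v\ne0$ is bounded in absolute value by $\|\Theta\|_x$. If $v$ is an eigenvector of a lift of $\rho(\gamma)$ with eigenvalue $\lambda$, then $|\lambda|\,\|v\|_{\gamma x}=\|v\|_x$. Integrating along the axis of $\gamma$ gives $r(\rho(\gamma))\le e^{\ell(\gamma)}$. If equality holds, then $\|\Theta\|_x=1$ on the axis.

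Put $K(\xi)=\ker(1-\Theta(\xi)^2)$. We claim that it depends only on $L$. After a unitary change of bases, $Z=\operatorname{diag}(I_k,Z')$ with $\|Z'\|<1$. The maximum principle applied to $f(z)/z$ shows that $f(z)=\operatorname{diag}(zI_k,f_0(z))$ on $L$. Hence the corresponding block $K(\xi)=\C^k\oplus\C^k$ lies in $K(\xi')$ for every unit vector $\xi'$ tangent to $L$. By symmetry the two are equal, and we write $K(L)$.

Now assume equality for a complex generic $\gamma$. The set of lines with $K(L)\ne0$ is closed and invariant, and contains the line through the axis of $\gamma$. By Proposition~\ref{prop:lines} it is all of $\cL$. The left ideals
\[
\End(\C^{p+q})\,(1-\Theta(\xi)^2)=\{b:\ bK(L)=0\}
\]
form an analytic family for the action of $\HH$ by conjugation.

By Lemma~\ref{lem:goursat} it remains to exclude $\LL=\G\times\HH$. In that case Theorem~\ref{thm:hull}, applied to the pairs $(a,1)$, shows that $K(L)$ is a fixed subspace $K_0\ne0$ for all regular $L$. Let $x$ be a point of a regular line. Then $K_0$ is the sum of its two Hodge pieces at $x$, both of the same dimension $k\ge1$. The regular lines are dense among the lines through $x$. So for a dense set of unit vectors $\xi\in T_x\B^n$, and hence for all of them, $df(\xi)$ maps one piece isometrically onto the other. The determinant of this map is a homogeneous polynomial of degree $k$ in $\xi\in\C^n$ with no nontrivial zero. This is impossible since $n\ge2$.
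\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:siu}]
By Lemma~\ref{lem:convex}(2), $\rho(\Gamma)$ is Zariski dense in $\HH=\PU(1,m)$. We first show that $\rho$ extends to an isomorphism $\G\to\HH$.

Under hypothesis (2) this is Theorem~\ref{thm:eigen}, since $\log r(h)$ is the translation length of $h\in\PU(1,m)$. Under hypothesis (1), consider the analytic family
\[
E(L)=\Span\{\sigma_{f(z)}:z\in L\}.
\]
If $f$ maps a geodesic into a complex subball, it maps the complex line through that geodesic into the same subball. By Proposition~\ref{prop:lines} this happens for some regular line $L$. Theorem~\ref{thm:hull} and Lemma~\ref{lem:span} give $\NN\ne\HH$, so $\NN$ is trivial and Lemma~\ref{lem:goursat} applies.

Thus $m=n$, and $\rho$ is induced by an isometry $j$ of $\B^n$. The map $j^{-1}\circ f$ is $\Gamma$-equivariant, Lipschitz and harmonic. By Lemma~\ref{lem:convex}(1), $f=j$.
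\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem{BFMS1} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).

\bibitem{BFMS2} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, \emph{Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds}, Invent. Math. 233 (2023).

\bibitem{BMSU} G.~Baldi, N.~Miller, M.~Stover and E.~Ullmo, \emph{Rich representations and superrigidity}, arXiv:2402.03601.

\bibitem{BU} G.~Baldi and E.~Ullmo, \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. 197 (2023).

\bibitem{Benoist} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

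\bibitem{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

\bibitem{CaoMok} H.-D.~Cao and N.~Mok, \emph{Holomorphic immersions between compact hyperbolic space forms}, Invent. Math. 100 (1990).

\bibitem{CT} J.~Carlson and D.~Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

\bibitem{CG} S.~S.~Chen and L.~Greenberg, \emph{Hyperbolic spaces}, in Contributions to Analysis, Academic Press, 1974.

\bibitem{Corlette} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem{Filip} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).

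\bibitem{FFL} S.~Filip, D.~Fisher and B.~Lowe, \emph{Finiteness of totally geodesic hypersurfaces}, arXiv:2408.03430.

\bibitem{Fisher} D.~Fisher, \emph{Superrigidity, arithmeticity, normal subgroups: results, ramifications and directions}, arXiv:2003.02956.

\bibitem{GGK} M.~Green, P.~Griffiths and M.~Kerr, \emph{Mumford--Tate groups and domains}, Ann. of Math. Studies 183, Princeton, 2012.

\bibitem{Griffiths} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970).

\bibitem{GS} P.~Griffiths and W.~Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969).

\bibitem{Hirzebruch} F.~Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem{KM} V.~Koziarz and J.~Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. 185 (2017).

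\bibitem{Maldague} A.~Maldague, \emph{Superrigidity of rich representations}, arXiv:2612.27651.

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{Narasimhan} R.~Narasimhan, \emph{Introduction to the theory of analytic spaces}, Lecture Notes in Math. 25, Springer, 1966.

\bibitem{Ratner} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem{Shah} N.~Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994).

\bibitem{Zeghib} A.~Zeghib, \emph{Sur une notion d'autonomie de syst\`emes dynamiques, appliqu\'ee aux ensembles invariants des flots d'Anosov alg\'ebriques}, Ergodic Theory Dynam. Systems 15 (1995).

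\end{thebibliography}

\end{document}
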